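\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wh}{\widehat}
\newcommand{\vac}{|0\rangle}
\newcommand{\bM}{\mathbb{M}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ini}{in}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\title[Quasi-lisse vertex algebras in arbitrary genus]{Quasi-lisse vertex algebras and differential equations in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B69, 14H10, 14F10, 17B63}
\keywords{Vertex algebras, Conformal blocks, Holonomic $D$-modules, Associated varieties, Symplectic singularities}

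\begin{document}

\begin{abstract}
Arakawa and Kawasetsu proved that the characters of a quasi-lisse vertex operator algebra satisfy a modular linear differential equation. We extend the finiteness behind this theorem from elliptic curves to pointed curves of any genus: for arbitrary ordinary modules over a quasi-lisse vertex operator algebra of CFT type, the sheaf of coinvariants is a holonomic twisted $D$-module. In particular, the spaces of conformal blocks are finite-dimensional. The main step is to show that the normalized closure of every symplectic leaf of the associated variety has symplectic singularities. An example in genus three shows that the sheaf need not be a vector bundle.
\end{abstract}

\maketitle

\section{Introduction}

A finitely strongly generated vertex operator algebra $V$ is {\em quasi-lisse} if its associated variety $X_V$ is a finite union of symplectic leaves. Arakawa and Kawasetsu introduced this class and proved that the normalized characters of ordinary $V$-modules satisfy a modular linear differential equation (MLDE) \cite[Theorems 5.1 and 5.7]{AK}, extending the result of Zhu \cite{Z} for lisse algebras. In geometric terms, the coinvariants of $V$ on the family of elliptic curves have finite rank, and the MLDE comes from their connection.

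This theorem has been developed in several directions. Hao Li \cite{Li2} treated superalgebras, twisted modules, and correlation functions in genus zero and one. Arakawa, van Ekeren and Li \cite{AEL} proved holonomicity over the moduli of elliptic curves with a line bundle for stably quasi-lisse algebras. Shan, Yan and Zhu \cite{SYZ} studied the coinvariants over the whole Weierstrass family. Alekseev and Liu \cite{AL} obtained vector bundles of coinvariants in genus zero for admissible affine vertex algebras. All these results concern genus at most one. In higher genus, the general finiteness theorems known to us assume that $V$ is lisse \cite{AN,DGT2}.

In this paper we remove the restriction on the genus. We also allow any number of modules, with no cofiniteness or semisimplicity hypothesis.

\begin{Th}\label{Th:main}
Let $V$ be a quasi-lisse vertex operator algebra of CFT type. Let $M_1,\dots,M_n$, $n\geq1$, be ordinary $V$-modules or, more generally, holonomic $V$-modules in the sense of Definition \ref{Def:hol}.
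\begin{enumerate}
\item For every family of smooth $n$-pointed projective curves with formal coordinates over a smooth variety $B$, the sheaf $\mc N$ of coinvariants of $M_1,\dots,M_n$ is a holonomic twisted $D_B$-module.
\item The space of conformal blocks is finite-dimensional on every smooth $n$-pointed projective curve, and on every nodal one with a marked point on each component.
\end{enumerate}
\end{Th}

Thus $\mc N$ is a vector bundle with a projectively flat connection on a dense open subset of $B$. Suppose that its rank is $\rho$ and trivialize the twist locally. For a section $m$ and a vector field $v$, the sections $m,\nabla_vm,\dots,\nabla_v^\rho m$ are linearly dependent. Hence, for a flat family $\varphi$ of conformal blocks, the correlation function $\varphi(m)$ satisfies a linear differential equation of order at most $\rho$ along $v$, with coefficients in $\mc O(B)$ independent of $\varphi$. These are the analogues of the MLDE in arbitrary genus. In the case treated in \cite{AK} one knows in addition that $\mc N$ is a vector bundle on all of $B$. We show in Section \ref{sec:ex} that this fails in genus three, so ``holonomic'' cannot be replaced by ``coherent over $\mc O_B$''.

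The proof rests on the following result, which is of independent interest.

\begin{Th}\label{Th:sympl}
Let $V$ be a quasi-lisse vertex operator algebra of CFT type. The normalization of the closure of any symplectic leaf of $X_V$ has symplectic singularities in the sense of Beauville \cite{Bea}.
\end{Th}

We prove Theorem \ref{Th:sympl} in Sections \ref{sec:filt}--\ref{sec:sing}, by estimating the position of the powers of the conformal vector in Li's filtration. In Section \ref{sec:main} we deform the coinvariants by inserting sources at auxiliary points. Theorem \ref{Th:sympl} and the residue theorem show that the classical limit of the deformation is isotropic. This is an analogue of the isotropy of the global nilpotent cone \cite{Lau,Gin}. We then bound $\mc N$ by means of a holonomic $D$-module, following the idea of Etingof and Schedler \cite{ES} on which \cite{AK} is based.

\section{Filtrations and the conformal vector}\label{sec:filt}

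Throughout, $V=\bigoplus_{\Delta\geq0}V_\Delta$ is quasi-lisse with $V_0=\C\vac$ and conformal vector $\omega$. We put $\partial=L_{-1}$, $u^N=u_{(-1)}^N\vac$, $R=V/C_2(V)$ and $X=X_V$. A vector and its class in $R$ are often denoted by the same letter.

The leaves $S$ of $X$ are smooth locally closed subvarieties, and the ideals $I_S$ of their closures are exactly the prime Poisson ideals of $R$ \cite{BG}. The bracket has weight $-1$. So each leaf is $\C^*$-stable, and its symplectic form $\Omega_S$ has weight $1$. We will use that the nilradical and the minimal primes of a commutative $\C$-algebra are stable under all derivations \cite[\S3.3]{Dix}.

A {\em monomial} is a vector $a^1_{(-1-n_1)}\cdots a^k_{(-1-n_k)}\vac$ with $a^i\in V$ and $n_i\geq0$. Its {\em defect} is $d=\sum n_i$. The monomials of defect $\geq t$ span Li's filtration $F^t$ \cite{Li1}. One has $F^1=C_2(V)$, and $\gr_FV$ is a commutative differential algebra generated by $R$. Given a subspace $W\subset V$ and $\epsilon\geq 0$, we obtain another filtration by giving a monomial the {\em order}
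\[
d+\epsilon\cdot\#\{i\mid a^i\in W\}.
\]
We denote it by $F_s^t$ if $W=\C\omega$ and $\epsilon=s\in[0,1]$. We denote it by $F^t_{\mf m}$ if $W$ is the preimage of a maximal ideal $\mf m\subset R$ and $\epsilon=1/3$.

\begin{Lem}\label{Lem:filt}
For each of these filtrations, the $n$-th product of vectors of orders $\geq t$ and $\geq t'$ has order $\geq t+t'-n-1$. For $F_s$ and $n\geq0$ it has order $\geq t+t'-n$.
\end{Lem}

\begin{proof}
Put $\delta=1$ for $F_s$ and $\delta=1/3$ for $F_{\mf m}$. Put $\nu(a)=\epsilon$ if $a\in W$ and $\nu(a)=0$ otherwise. For $j\geq0$, the vector $a_{(j)}b$ is a sum of vectors $\partial^kc$ with
\[
k+\nu(c)\geq\nu(a)+\nu(b)-j-1+\delta .
\]
For $F_{\mf m}$ the right side is $\leq0$. For $F_s$ this follows from $\omega_{(0)}b=\partial b$, $a_{(0)}\omega\in\partial V$ and $\omega_{(1)}\omega=2\omega$. By the commutator formula and induction on the length of a monomial, $a_{(n)}$ raises the order by at least $\nu(a)-n-1+\delta$ for $n\geq0$. The formula for the modes of $a_{(-1-k)}v$ and a second induction on the length finish the proof, as in \cite{Li1}.
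\end{proof}

Hence $\gr_sV=\bigoplus_tF_s^t/F_s^{>t}$ is a commutative algebra, on which $\partial$ and the $a_{(n)}$, $n\geq0$, induce derivations of degrees $1$ and $-n$. For $s>0$ its degree zero part is $R/(\omega)$. Let $L$ be the class of $\omega$ in degree $s$, and set
\[
s_0=\sup\{s\in[0,1]\mid L\text{ is nilpotent in }\gr_sV\}.
\]
The set contains $0$ by \cite[Proposition 3.3]{AK}.

\begin{Lem}\label{Lem:s0}
\begin{enumerate}
\item We have $s_0>0$. If $s_0<1$, then $L$ is not nilpotent in $\gr_{s_0}V$.
\item Let $\eta>0$. If $N$ is large, then $u^N\in F^{(s_0-\eta)N}$ for all $u\in\omega+F^1$.
\end{enumerate}
\end{Lem}

\begin{proof}
A relation $L^k=0$ expresses $\omega^k$ as a finite sum of monomials of order $>ks$. These inequalities persist when $s$ is slightly increased, which gives (1).

Choose $s>s_0-\eta$ for which $L$ is nilpotent. Then all $\partial^nL$ are nilpotent. So for each $m$ there is $K$ such that a monomial with at least $K$ factors $\omega_{(-1-n)}$, $n<m$, is a sum of monomials of larger order. Only finitely many orders occur in each conformal weight. Therefore $F_s^t$ is spanned by monomials of order $\geq t$ with at most $K+d/m$ factors $\omega$, and these satisfy $d(1+1/m)\geq t-K$. Since $u^N\in F_s^{sN}$, we get (2) by taking $m$ large.
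\end{proof}

\section{The conformal vector near a symplectic leaf}\label{sec:local}

Let $x$ be a point of a leaf $S$, with maximal ideal $\mf m$, and let $\wh R$ be the completion of $R$ at $x$. By the formal Darboux--Weinstein theorem \cite[Proposition 3.3]{Kal},
\[
\wh R=A[[p,q]],\qquad I_S\wh R=\mf m_A\wh R .
\]
Here $p=(p_i)$ and $q=(q_i)$ are canonical coordinates, and their centralizer $A$ is a complete local Poisson algebra with maximal ideal $\mf m_A$. The derivation $E$ induced by $L_0$ satisfies
\begin{equation}\label{eq:euler}
E\{a,b\}=\{Ea,b\}+\{a,Eb\}-\{a,b\}.
\end{equation}
By \eqref{eq:euler} and the Poincar\'e lemma in the variables $p,q$, there is $h\in\wh R$ such that $\Theta=E-\{h,\cdot\}$ satisfies $\Theta p_i=p_i/2$ and $\Theta q_i=q_i/2$. As $\Theta$ also satisfies \eqref{eq:euler} and preserves $I_S\wh R$, it preserves $A$ and $\mf m_A$.

Take finitely many vectors whose classes lie in $\mf m$ and span $\mf m/\mf m^2$. Since $R$ generates $\gr_FV$, the monomials of defect $\geq d$ in these vectors span $F^d$ modulo any $F^t_{\mf m}$. In particular $V/F_{\mf m}^t$ is finite-dimensional. Let $\wh V=\varprojlim V/F^t_{\mf m}$ and let $\wh F^d$ be the closure of $F^d$, so that $\wh V/\wh F^1=\wh R$. By Lemma \ref{Lem:filt}, all products extend continuously to $\wh V$. Lift $h$ to $\wh V$, and lift $\Theta$ to the operator $\Theta=L_0-h_{(0)}=(\omega+\partial h)_{(1)}$. Then
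\begin{equation}\label{eq:theta}
\Theta(a_{(n)}b)=(\Theta a)_{(n)}b+a_{(n)}\Theta b-(n+1)a_{(n)}b .
\end{equation}
So $\Theta$ preserves $\wh F^d$ and acts on each $V/F^t_{\mf m}$. Thus $\wh V$ is the product of its generalized eigenspaces, defined as inverse limits. We call their elements simply {\em eigenvectors}.

Choose eigenvectors $z_1,\dots,z_\ell\in\wh V$ that lift the $p_i$, the $q_i$ and a set of generators of $\mf m_A$. Let $w_i$ be the real part of the eigenvalue of $z_i$, and fix $C\geq\max(1,w_1,\dots,w_\ell)$.

\begin{Lem}\label{Lem:scaling}
There is $u\in\omega+\partial h+\wh F^2$ with the following property. For $\eta>0$ and large $N$, the vector $u^N$ lies in the closed span of the monomials in the $z_i$ that satisfy
\begin{equation}\label{eq:scaling}
d\geq(s_0-\eta)N,\qquad d+\textstyle\sum w=2N,
\end{equation}
where the sum runs over the factors of the monomial.
\end{Lem}

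\begin{proof}
By skew-symmetry, $h_{(0)}\omega\equiv\partial L_0h-\partial h$ and $\partial(h_{(0)}h)\equiv0$ modulo $\wh F^2$. Hence $(\Theta-2)(\omega+\partial h)\in\wh F^2$. Let $u$ be the component of $\omega+\partial h$ with eigenvalue $2$. By Lemma \ref{Lem:s0}, $u^N$ lies in the closed span of the monomials in the $z_i$ with $d\geq(s_0-\eta)N$. By \eqref{eq:theta}, these monomials are eigenvectors, and $u^N$ is one with eigenvalue $2N$. It remains to project to this eigenspace.
\end{proof}

We now show that $s_0=1$. The next lemma is a noncommutative substitute for the existence of a point at which a spectral radius is attained (cf.\ \cite[Chapter 1]{Ber}). Given $x\in S$ and an integer $m\geq 0$, call an operator $a_{(-1-n)}$ {\em small} if $n=0$ and $a\in\mf m$, or if $0\leq n\leq m$ and $a\in I_S$.

\begin{Lem}\label{Lem:point}
Suppose that $s=s_0<1$. Then there is a point $x\in X$ such that for every $m$ there are $\epsilon>0$ and a function $o\colon V\to[0,\infty]$ with the following properties.
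\begin{enumerate}
\item Each set $\{o\geq t\}$ is a linear subspace.
\item $o(u^N)=sN$ for all $u\in\omega+F^1$ and all $N$.
\item A monomial of defect $d$ with $j$ small factors has $o\geq d+\epsilon j-1$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mc U^t$ be the span of the operators $v^1_{(-1)}\cdots v^k_{(-1)}$ with $v^i\in F_s^{t_i}$ and $\sum t_i\geq t$. By Lemma \ref{Lem:filt},
\begin{equation}\label{eq:comm}
F_s^t=\mc U^t\vac,\qquad[\mc U^t,\mc U^{t'}]\subset\mc U^{t+t'+1}.
\end{equation}

{\em Step 1: the leaf.} Put $H=\gr_sV$. By Lemma \ref{Lem:s0} there is a minimal prime $\mf p\subset H$ with $L\notin\mf p$. It is homogeneous and stable under $\partial$ and all $a_{(0)}$. So its preimage in $R$ is $I_S$ for a leaf $S$. The ideal $I_m\subset\mf p$ generated by the $\partial^nI_S$, $n\leq m$, is finitely generated. As $\mf p$ is minimal, some homogeneous $g_m\notin\mf p$ annihilates a power of $I_m$.

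Let $f\in R\setminus I_S$ vanish on $\overline S\setminus S$, and let $a_1,\dots,a_r\in V$ give a transcendence basis of $R/I_S$. The domain
\[
(H/\mf p)[L^{-1},f^{-1},g_0^{-1},g_1^{-1},\dots]
\]
is a countable union of finitely generated algebras. Therefore, for $\lambda\in\C^r$ outside countably many hypersurfaces, the elements $a_i-\lambda_i$ generate a proper ideal in it and cut out a finite subset of $\overline S$. We will choose $\lambda$ outside these hypersurfaces, one coordinate at a time.

{\em Step 2: the point.} Put $T_i=(a_i)_{(-1)}-\lambda_i$ and define
\[
F_{[0]}^t=F_s^t,\qquad F_{[i]}^t=\sum_{k\geq0}T_i^kF_{[i-1]}^{t-k/3}.
\]
The jumps of these filtrations form a discrete subset of $[0,\infty)$. Commuting an operator past $T_i^k$ by \eqref{eq:comm}, we obtain:
\begin{itemize}
\item[$(*)$] if $Q\in\mc U^t$ raises $F_{[i-1]}$ by $t+\gamma$, where $0\leq\gamma\leq1/3$, then it raises $F_{[i]}$ by $t+\gamma$.
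\end{itemize}
In particular $(a_i)_{(-1)}$ acts on the associated graded space of $F_{[i-1]}$. This space has countable dimension, so we may also require that $\lambda_i$ is not an eigenvalue. Then
\begin{equation}\label{eq:inj}
T_iv\in F_{[i-1]}^t\ \Longrightarrow\ v\in F_{[i-1]}^t .
\end{equation}
Fix $t$ and put $Z_i=F_{[i]}^{>t}+\sum_{j>i}T_jF_{[i]}^t$. We have
\[
F_{[i]}^t\subset F_{[i-1]}^t+T_iF_{[i]}^{t-1/3},\qquad
T_jT_iF_{[i]}^{t-1/3}\subset F_{[i]}^{>t}+T_iV=F_{[i-1]}^{>t}+T_iV .
\]
With \eqref{eq:inj} this gives $F_s^t\cap Z_i\subset Z_{i-1}$. Hence
\begin{equation}\label{eq:strict}
F_s^t\cap F_{[r]}^{>t}\subset F_s^{>t}+\textstyle\sum_iT_iF_s^t .
\end{equation}

Let $\mf t\subset H$ be the ideal generated by the $a_i-\lambda_i$. By Step 1 there is a prime $\mf q\supset\mf p+\mf t$ that avoids $L$, $f$ and all $g_m$. Its preimage in $R$ is the maximal ideal $\mf m$ of a point $x\in S$, which is isolated in $\overline S\cap\{a=\lambda\}$.

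{\em Step 3: the function $o$.} Fix $m$. Multiplying $g_m$ by a suitable element of $R\setminus\mf m$, we get a homogeneous $g\notin\mf q$ and $K\geq 1$ with
\begin{equation}\label{eq:nil}
g^K(\mf mH+I_m)^K\subset\mf t .
\end{equation}
Let $e$ be the degree of $g$ and let $G\in\mc U^e$ lift $g$. Define
\[
o'(v)=\sup\{t\mid v\in F_{[r]}^t\},\qquad o(v)=\lim_{k\to\infty}\bigl(o'(G^kv)-ke\bigr).
\]
The sequence is nonnegative and nondecreasing. So (1) holds, and $o(Gv)=o(v)+e$. Since $s<1$, the class of $G^ku^N$ in $H$ is $g^kL^N\notin\mf t$. Thus (2) follows from \eqref{eq:strict}.

If $Q\in\mc U^t$ raises $o'$ by $t+\gamma$ with $0\leq\gamma\leq1/3$, then it raises $o$ by the same amount. Indeed,
\[
G^kQv=\sum_j\tbinom kj(\ad G)^j(Q)\,G^{k-j}v,
\]
and $(\ad G)^j(Q)$ raises $o'$ by $t+je+\max(j,\gamma)$. The terms with large $j$ are therefore negligible uniformly in $k$, and in the others we let $k\to\infty$.

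Let $Y_1,\dots,Y_K$ be small operators of total defect $d'$. Put $Q=G^KY_1\cdots Y_K$ and $t=Ke+d'$. By \eqref{eq:nil}, $Q=Q'+\sum T_iQ_i$ with $Q',Q_i\in\mc U^t$ and $Q'\vac\in F_s^{t+\gamma}$. Here $\gamma\in(0,1/3]$ can be chosen independently of the $Y_i$, since $t$ takes finitely many values. By \eqref{eq:comm}, $Q'$ raises $F_s$ by $t+\gamma$. By $(*)$, $Q$ raises $o'$, and hence $o$, by $t+\gamma$. So $Y_1\cdots Y_K$ raises $o$ by $d'+\gamma$.

Finally, in a monomial as in (3), move the factors that are not small to the right. Each commutator uses up one small factor and gains $1$ by \eqref{eq:comm}. A term with $k$ commutators thus has
\[
o\geq d+k+\gamma\lfloor(j-k)/K\rfloor\geq d+\gamma j/K-1 .\qedhere
\]
\end{proof}

\begin{Pro}\label{Pro:one}
We have $s_0=1$.
\end{Pro}

\begin{proof}
Suppose that $s=s_0<1$. Take $x$ as in Lemma \ref{Lem:point}, and then $z_i$, $C$ and $u$ as above. Take $m\geq2C$, with the corresponding $\epsilon$ and $o$, and put $\eta=\epsilon/(8C)$.

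Consider a monomial satisfying \eqref{eq:scaling}, with $j$ small factors. A factor $(z_i)_{(-1-n)}$ that is not small has $w_i\leq n/2$, because either $w_i=1/2$ and $n\geq1$, or $n>m$. Hence $2N\leq3d/2+Cj$. So $d\geq7N/6$ or $j\geq N/(4C)$. In both cases $d+\epsilon j-1\geq sN+1$ when $N$ is large.

By property (3), the subspace $O=\{o\geq sN+1\}$ contains some $F^t_{\mf m}$, so it is open in $V$. Approximate each $z_i$ by vectors of $V$ with class in $\mf m$, and in $I_S$ if $z_i$ lifts an element of $\mf m_A$. Then (3) shows that our monomials lie in the closure of $O$, and hence so does $u^N$. It follows that $u'^N\in O$ for $u'\in\omega+F^1$ close to $u$. This contradicts property (2).
\end{proof}

\begin{Pro}\label{Pro:positive}
Let $x\in X$ be any point. Let $P\subset A$ be a $\Theta$-stable prime Poisson ideal such that the bracket of $A/P$ is nonzero. Then $\Theta$ has an eigenvalue with positive real part on the cotangent space of $A/P$.
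\end{Pro}

\begin{proof}
Suppose not. Let $J=(p,q,P)\subset\wh R$, and let $\pi\colon\wh V\to\wh R/J=A/P$ be the projection. Then $\pi(z_i)=0$ whenever $w_i>0$. Also $\pi(\omega)=0$, as $\omega$ is nilpotent in $R$. By \eqref{eq:euler}, $\Theta\neq0$ on $A/P$. Choose $y\in\wh V$ lifting an element of $A$, with $\pi(\Theta y)\neq0$. Note that $\{y,J\}\subset J$.

By skew-symmetry, $y_{(1)}u\equiv\Theta y$ modulo $\wh F^1$. First modes act on $\gr_1V$ as derivations of degree $-1$, and $\omega+F^1\subset F_1^1$. By continuity we get
\begin{equation}\label{eq:nonzero}
\pi(y_{(1)}^Nu^N)=N!\,\pi(\Theta y)^N\neq0 .
\end{equation}

Now give a monomial in vectors of $\wh V$ the order $d+j/3$, where $j$ counts the factors in $\ker\pi$. A zero mode is a derivation, so it lowers this order by at most $1/3$. From $\{y,J\}\subset J$ and
\[
[y_{(1)},a_{(-1-n)}]=(y_{(0)}a)_{(-n)}+(y_{(1)}a)_{(-1-n)}
\]
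we see that $y_{(1)}$ lowers it by at most $1$. Therefore $\pi\circ y_{(1)}^N$ kills all monomials of order $>N$. Take $\eta<1/(3C)$ in Lemma \ref{Lem:scaling}. By Proposition \ref{Pro:one}, a monomial satisfying \eqref{eq:scaling} has either $d>N$, or $d\geq(1-\eta)N$ and $j\geq N/C$. Its order exceeds $N$ in both cases, contrary to \eqref{eq:nonzero}.
\end{proof}

\section{Singularities of the associated variety}\label{sec:sing}

The boundary of a leaf has codimension at least two in its closure. So Theorem \ref{Th:sympl} follows from the first assertion of the next theorem.

\begin{Th}\label{Th:form}
Let $S$ be a leaf and $\pi\colon\widetilde S\to\overline S$ a resolution that is an isomorphism over $S$. Then $\Omega_S$ extends to a regular form $\widetilde\Omega$ on $\widetilde S$. If the generic point of an irreducible subvariety $Y\subset\widetilde S$ maps to a leaf $S'$, then $\widetilde\Omega|_Y=\pi^*\Omega_{S'}$ generically on $Y$.
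\end{Th}

\begin{proof}
Let $\widetilde\Omega$ be the rational form defined by $\Omega_S$. Let $Y$ be a prime divisor whose generic point maps to a leaf $S'\neq S$. Let $e\in Y$ be a general point and $x=\pi(e)\in S'$. We first assume:
\begin{itemize}
\item[$(\dagger)$] $\widetilde\Omega$ has no pole over $U\setminus S'$, for some neighborhood $U$ of $x$.
\end{itemize}

Choose coordinates $z,\zeta_1,\zeta_2,\dots$ at $e$ with $Y=\{z=0\}$, and let $v$ be the $z$-adic valuation. Write $\wh R=A[[p,q]]$ at $x$, and let $\psi\colon\wh R\to\C[[z,\zeta]]$ be the pullback. Since $\pi$ has generic rank $\dim S$, the kernel of $\psi$ is a minimal prime over $I_S\wh R$. It is therefore Poisson and $\Theta$-stable, and so it equals $P[[p,q]]$ for a $\Theta$-stable prime Poisson ideal $P\subset A$. The domain $\bar A=A/P$ has dimension $k=\dim S-\dim S'>0$, and its bracket is generically nondegenerate.

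Decompose $\bar A=\prod_{w\in\mathbb R}\bar A_w$ according to the real parts of the eigenvalues of $\Theta$. Choose nonzero generators $y_i\in\bar A_{w_i}$ of the maximal ideal, numbered so that $\Pi=(\{y_i,y_j\})_{i,j\leq k}$ has nonzero determinant. The open set $\det\Pi\neq0$ of $\Spec\bar A[[p,q]]$ maps to $S$, and there
\[
\Omega_S=\Omega_0+\Omega_1,\qquad\Omega_1=\textstyle\sum c_{ij}\,dy_i\wedge dy_j .
\]
Here $\Omega_0$ is the standard form in $p,q$, and $(c_{ij})$ is a constant multiple of $\Pi^{-1}$. By \eqref{eq:euler}, $\Omega_1$ is homogeneous of degree $1$. We claim that
\begin{equation}\label{eq:val}
v\bigl(\psi^*\Omega_1(D_1,D_2)\bigr)>0\quad\text{for }D_1,D_2\in\{z\partial_z,\partial_{\zeta_1},\partial_{\zeta_2},\dots\}.
\end{equation}

Suppose that this fails. Since $I_{S'}$ generates the maximal ideal of $\bar A$, all $v(\psi y_i)$ are positive. By Proposition \ref{Pro:positive} some $w_i$ is positive. Put $t_0=\min_{w_i>0}v(\psi y_i)/w_i$ and let $0<t<t_0$. On the group ring $\C[[z,\zeta]][\mu^{\mathbb R}]$ consider the valuation
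\[
v_t\bigl(\textstyle\sum c_w\mu^w\bigr)=\min_w\,(v(c_w)-tw),
\]
and let $\mc K$ be the completed fraction field. Extend $D_1,D_2$ to $\mc K$ by $D_i\mu^w=0$. They do not decrease $v_t$. The rule $\psi_t(a)=\mu^w\psi(a)$ for $a\in\bar A_w$ gives $v_t(\psi_ty_i)>0$ for all $i$. So it extends to a continuous homomorphism from $\bar A$ to the valuation ring of $\mc K$.

Setting $p=q=0$, we obtain a map from the spectrum of this valuation ring to $\overline S$. It sends the closed point to $x$. It sends the generic point to $S$, because $\det\Pi$ is homogeneous and so has nonzero image. The map lifts to $\widetilde S$ by properness. By homogeneity,
\[
\psi_t^*\Omega_S(D_1,D_2)=\mu\cdot\psi^*\Omega_1(D_1,D_2),
\]
which has valuation $\leq-t$. By $(\dagger)$ there is $c\geq 1$, independent of $t$, such that $f^c\widetilde\Omega$ is regular over $U$ for all $f\in I_{S'}$. Hence $c\,v_t(\psi_tf)\geq t$ for these $f$, and so $c\,v_t(\psi_ty_i)\geq t$ for all $i$. This is false for $t$ close to $t_0$, which proves \eqref{eq:val}.

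By \eqref{eq:val}, $\psi^*\Omega_1$ has no pole along $Y$ and restricts to zero on $Y$. Thus $\widetilde\Omega$ has no pole along $Y$, and $\widetilde\Omega|_Y=\psi^*\Omega_0|_Y=\pi^*\Omega_{S'}$.

Now suppose that $\widetilde\Omega$ has poles. Let $S'$ be a leaf of maximal dimension meeting the image of the polar divisor. Then some component $Y$ of this divisor maps generically to $S'$, and $(\dagger)$ holds. This is a contradiction. So $\widetilde\Omega$ is regular and $(\dagger)$ always holds. This proves the second assertion for divisors over the boundary. Any subvariety over the boundary is dominated by such a divisor on a higher resolution, and the case $S'=S$ is trivial.
\end{proof}

We restate this in the form needed below. Let $T$ be a $\C$-algebra that is a domain, with derivations $D_1,D_2$, and let $\sigma\colon R\to T$ be a homomorphism. The generic point of $\Spec T$ maps to some leaf $S$. Put
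\[
\Omega(\sigma)=\sigma^*\Omega_S(D_1,D_2)\in\operatorname{Frac}T .
\]
Let $\lambda\neq0$ be killed by $D_1$ and $D_2$, and put $\sigma^\lambda(a)=\lambda^\Delta\sigma(a)$ for $a\in R_\Delta$. Then
\begin{equation}\label{eq:weight}
\Omega(\sigma^\lambda)=\lambda\,\Omega(\sigma).
\end{equation}

\begin{Lem}\label{Lem:val}
\begin{enumerate}
\item If $T$ is Noetherian and regular, then $\Omega(\sigma)\in T$.
\item If $T=\C[[\zeta]][[z]]$ and $D_i=\partial_{\zeta_i}$, then $\Omega(\sigma)|_{z=0}=\Omega(\sigma|_{z=0})$.
\item Let $T=\C((z))[[\zeta]]$ and $D_i=\partial_{\zeta_i}$. Let $\gamma\colon R\to T$ be a homomorphism, $a\in R$, $u\in(\zeta)$ and $\sigma=\gamma\circ\exp(u\{a,\cdot\})$. Then, with a universal sign,
\[
\Omega(\sigma)=\Omega(\gamma)\pm\bigl(D_1u\,D_2\gamma(a)-D_2u\,D_1\gamma(a)\bigr).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
After localizing $T$ at a prime of height one, $\sigma$ lifts to $\widetilde S$. So (1) follows from the regularity of $\widetilde\Omega$ and the normality of $T$. For (2), localize at $(z)$ and apply Theorem \ref{Th:form} to the closure $Y$ of the image of the closed point.

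In (3), $\sigma$ and $\gamma$ annihilate the same Poisson ideals, so they determine the same leaf $S$. The formal Hamiltonian flow $\Phi$ of $a$, with time $u$, satisfies $\Phi^*\Omega_S=\Omega_S\pm du\wedge da$. Multiply this by $f\cdot\Phi^*f$, where $f\in R\setminus I_S$ is chosen to clear the denominators of $\Omega_S$ and to kill the torsion of the K\"ahler forms on $\overline S$. We get an identity between power series in $u$ whose coefficients are K\"ahler forms on $\overline S$. Evaluate it at $(u,\gamma)$ and divide by $\gamma(f)\sigma(f)\neq0$.
\end{proof}

\section{Holonomic modules}\label{sec:mod}

Let $M$ be a $\mathbb Z_{\geq0}$-gradable weak $V$-module generated by a finite-dimensional subspace $W$. Let $G_pM$ be spanned by the vectors $a^1_{(n_1)}\cdots a^k_{(n_k)}w$ with $w\in W$, $n_i\in\mathbb Z$, $a^i\in V_{\Delta_i}$ and $\sum\Delta_i\leq p$. For $a\in V_\Delta$, the mode $a_{(n)}$ induces an operator of degree $\Delta$ on $\gr_GM$, called its {\em symbol}. Symbols commute by the commutator formula, so a symbol that kills $W=G_0M$ is zero. Taking the symbol of the field $a(z)$ defines an algebra homomorphism
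\[
\gamma\colon R\to(\End\gr_GM)((z)).
\]
For $M=V$ and $W=\C\vac$, the series $\gamma(a)$ have no poles.

\begin{Def}\label{Def:hol}
The module $M$ is {\em holonomic} if $W$ can be chosen so that the following hold.
\begin{enumerate}
\item For $a\in R_\Delta$, the series $z^\Delta\gamma(a)$ has no pole.
\item The kernel of the homomorphism $a\mapsto z^\Delta\gamma(a)|_{z=0}$ has isotropic zero set $Z\subset X$. That is, for every leaf $S$, the form $\Omega_S$ vanishes on the smooth locus of every subvariety of $Z\cap S$.
\end{enumerate}
\end{Def}

Recall that $M$ is {\em ordinary} if $L_0$ is semisimple on $M$, with finite-dimensional eigenspaces and with spectrum bounded below in each coset of $\mathbb Z$.

\begin{Lem}
Every ordinary $V$-module is holonomic.
\end{Lem}

\begin{proof}
There are finitely many simple ordinary modules \cite[Theorem 4.1]{AK}. Choose an $L_0$-eigenvalue $h_i$ of each, and put $W=\sum_i\sum_{j\geq0}M_{h_i-j}$. The quotient of $M$ by the submodule generated by $W$ has no simple subquotient, so it is zero. For $a\in V_\Delta$ with $\Delta\geq1$, the modes $a_{(n)}$ with $n\geq\Delta-1$ preserve $W$. So their symbols vanish. This gives (1), and (2) with $Z\subset\{0\}$.
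\end{proof}

\section{Differential equations in arbitrary genus}\label{sec:main}

In this section we prove Theorem \ref{Th:main}. Let $\mc C\to B$ be the family of curves, with marked points $P_1,\dots,P_n$. We write $z$ for the formal coordinate at any marked point. When $B$ is a point we allow the curve to be nodal. A holonomic module on a point is a finite-dimensional vector space, so this case gives part (2).

We may assume that $B$ is affine. Then the complement $\mc C^\circ$ of the marked points is affine. Let $K$ be the relative dualizing sheaf. The module $\mc N$ is the quotient of $\mc O(B)\otimes M_1\otimes\dots\otimes M_n$ by the action of the chiral Lie algebra of $\mc C^\circ$, and conformal blocks are the linear forms on its fibers. We use the following standard facts \cite[Chapters 9, 10 and 17]{FBZ}, \cite{DGT1,DGT2}.
\begin{enumerate}
\item[(C1)] For $a\in V_\Delta$ and $f\in H^0(\mc C^\circ,K^{1-\Delta})$, the chiral Lie algebra contains an element $a[f]$ that acts by $\sum_P\Res_Pf(z)a(z)dz$, plus terms of the same form involving vectors of weight $<\Delta$.
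\item[(C2)] $\mc N$ is a module over the differential operators twisted by a complex power of the Hodge line bundle. Where this bundle is trivial, $\mc N$ is a $D_B$-module. A vector field $v$ then acts by the sum of $v$, a function, and an operator $\sum_P\Res_Pf_P(z)\omega(z)dz$ with $f_P\in\mc O(B)((z))$.
\item[(C3)] $\mc N$ commutes with base change. It is unchanged, together with its connection, when marked points carrying the module $V$ are added.
\end{enumerate}

Holonomicity is local in the \'etale topology. So we may assume that the Hodge line bundle is trivial, and that $B$ has \'etale coordinates with dual vector fields $\partial_1,\dots,\partial_b$, where $b=\dim B$.

Fix homogeneous vectors of positive weight that generate $R$. Add marked points $Q_1,\dots,Q_r$ carrying $V$, and assign to each $Q_j$ one of these generators $a_j$, of weight $\Delta_j$. Take so many points that, for each generator $a$ of weight $\Delta$,
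\begin{equation}\label{eq:H1}
H^1\Bigl(K^{1-\Delta}\bigl(-\Delta\textstyle\sum_iP_i+\sum_{a_j=a}Q_j\bigr)\Bigr)=0
\end{equation}
on every fiber. From now on the $Q_j$ are also removed from $\mc C^\circ$. Put
\[
\bM=\mc O(B)\otimes M_1\otimes\dots\otimes M_n\otimes V^{\otimes r},
\]
with the tensor product $G$ of the filtrations of Section \ref{sec:mod}. Let $W$ be the tensor product of the generating subspaces. Let $\mc S\subset\End\gr\bM$ be the commutative algebra generated by $\mc O(B)$ and all symbols, so that $\gr\bM=\mc SW$. Each marked point $P$ gives a homomorphism $\gamma_P\colon R\to\mc S((z))$. Let $\alpha_j$ be the operator $(a_j)_{(-1)}$ at $Q_j$, and let $\xi_j\in\mc S$ be its symbol.

\subsection{The classical limit}
Introduce variables $t_1,\dots,t_r$ and put
\[
\sigma_{P_i}=\gamma_{P_i},\qquad\sigma_{Q_j}=\gamma_{Q_j}\circ\exp\bigl(-(t_j/z)\{a_j,\cdot\}\bigr).
\]
For $a$ and $f$ as in (C1), put
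\[
\ell(a,f)=\sum_P\Res f(z)\,\sigma_P(a)\,dz\in\mc S[[t]],
\]
where $P$ runs over all marked points. Let $\mc A$ be the quotient of $\mc S[[t]]$ by the ideal of all sums $\sum_k\ell(a^k,f_k)c_k$ in which $c_k\to0$ $t$-adically.

\begin{Pro}\label{Pro:dim}
The ring $\mc A$ is a quotient of $\mc O(B)[\xi][[t]]$, and $\dim\mc A\leq b+r$.
\end{Pro}

\begin{proof}
Let $a$ be a generator of weight $\Delta$. The symbol of $a_{(k)}$ vanishes at $P_i$ for $k\geq\Delta$, and at $Q_j$ for $k\geq0$. By \eqref{eq:H1}, the symbol of any mode of $a$ is therefore an $\mc O(B)$-linear combination of the $\xi_j$ plus some $\ell(a,f)|_{t=0}$. These symbols generate $\mc S$, so the first assertion follows by successive approximation in $t$.

It remains to show that each fiber of $\Spec\mc A$ over a closed point of $B$ has dimension $\leq r$. Let $C$ be the corresponding curve. Take an irreducible component, of dimension $k$, of the completion of the fiber at a closed point. Resolve its singularities and complete at a closed point of the resolution. This gives a homomorphism $\mc A\to\C[[\zeta_1,\dots,\zeta_k]]$ such that $t_j\in(\zeta)$ and the Jacobian matrix of $(t,\xi)$ has generic rank $k$. We will show that
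\begin{equation}\label{eq:isotropic}
\textstyle\sum_jdt_j\wedge d\xi_j=0
\end{equation}
in the variables $\zeta$, which implies $k\leq r$. Let $D_1,D_2$ be any two of the $\partial_{\zeta_i}$.

The $\sigma_P$ are now homomorphisms $R\to\C((z))[[\zeta]]$, and all $\ell(a,f)$ vanish. Apply Serre duality to each coefficient in $\zeta$. It shows that, for $a\in R_\Delta$, the series $\sigma_P(a)dz^\Delta$ are the expansions of a single element
\[
\sigma(a)\in H^0(C^\circ,K^\Delta)[[\zeta]].
\]
Let $C'\subset C^\circ$ be a smooth connected affine open set with a nowhere vanishing $1$-form $\kappa$. Then $\sigma_\kappa(a)=\sigma(a)/\kappa^\Delta$ defines a homomorphism $R\to\mc O(C')[[\zeta]]$. By Lemma \ref{Lem:val}(1), the coefficients of $\Omega(\sigma_\kappa)\kappa$ are regular $1$-forms on $C'$. By \eqref{eq:weight} they do not depend on $\kappa$. So they glue to a series of regular $1$-forms on the smooth locus of $C^\circ$, with expansion $\Omega(\sigma_P)dz$ at each marked point $P$. We compute its residues.

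At $P_i$, put $\gamma'(a)=z^\Delta\sigma_{P_i}(a)$, which has no pole. By \eqref{eq:weight} and Lemma \ref{Lem:val}(2), the residue is $\Omega(\gamma'|_{z=0})$. This is zero because $M_i$ is holonomic.

At the two branches of a node, $\sigma(a)=\gamma_\pm(a)(dz_\pm/z_\pm)^\Delta$, where $\gamma_\pm(a)$ is regular and $\gamma_-(a)|_{0}=(-1)^\Delta\gamma_+(a)|_{0}$. In the same way the residues are $\Omega(\gamma_\pm|_0)$, and they cancel by \eqref{eq:weight}.

At $Q_j$, the series $\Omega(\gamma_{Q_j})$ has no pole by Lemma \ref{Lem:val}(1), and $\gamma_{Q_j}(a_j)|_{z=0}=\xi_j$. By Lemma \ref{Lem:val}(3), the residue is $\pm(D_1t_j\,D_2\xi_j-D_2t_j\,D_1\xi_j)$, with a sign independent of $j$.

The residue theorem now gives \eqref{eq:isotropic}.
\end{proof}

\subsection{A degeneration lemma}
Let $\mc D$ be the ring of differential operators on $B\times\C^r$. Denote the coordinates on $\C^r$ by $\tau_j$, and write $\xi_j$ also for $\partial/\partial\tau_j$. Let $\mc R\subset\mc D[\hbar]$ be the subalgebra generated by $\mc O(B)$, $\hbar$ and
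\[
\xi_j,\qquad t_j=\hbar\tau_j,\qquad\eta_i=\hbar^3\partial_i .
\]
It is graded by the powers of $\hbar$ in $\mc D[\hbar]$. Let $\wh{\mc R}\subset\mc D[[\hbar]]$ be the product of its graded pieces. Then
\[
\wh{\mc R}/\hbar\wh{\mc R}=\mc O(B)[\xi][[t,\eta]]
\]
is a commutative regular ring whose maximal ideals have height $2(b+r)$. For a left submodule $I\subset\wh{\mc R}\otimes W$, let $\ini I\subset\mc D\otimes W$ be the span of the lowest nonzero $\hbar$-coefficients of its elements. The following lemma is a formal version of the fact that Gr\"obner deformations preserve holonomicity (cf.\ \cite{SST}).

\begin{Lem}\label{Lem:deg}
Suppose that $\mc M=(\wh{\mc R}\otimes W)/I$ has no $\hbar$-torsion and that the support of $\mc M/\hbar\mc M$ has dimension $\leq b+r$. Then $\mc M_0=(\mc D\otimes W)/\ini I$ is a holonomic $\mc D$-module.
\end{Lem}

\begin{proof}
For a module $N$ over a ring $\Lambda$, let $j(N)$ be the least $i$ with $\operatorname{Ext}^i_\Lambda(N,\Lambda)\neq0$. We use the following theorem \cite[Chapter III, \S2]{LO}. If $\Lambda$ is complete for a $\mathbb Z$-filtration and $\gr\Lambda$ is Noetherian and Auslander regular, then so is $\Lambda$, and $j(N)=j(\gr N)$ for every good filtration of a finitely generated module $N$.

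The $\hbar$-adic filtration of $\wh{\mc R}$ gives $j(\mc M)=j(\mc M/\hbar\mc M)\geq b+r$. The ring $\mc R$ is Auslander regular, since its filtration by the degree in $\xi,t,\eta$ has a commutative regular associated graded ring. So we may also apply the theorem to the filtration of $\wh{\mc R}$ induced from $\mc D[[\hbar]]$, whose associated graded ring is $\mc R$. It gives $j(\gr\mc M)\geq b+r$. Inverting $\hbar$ does not decrease $j$. It turns $\mc R$ into $\mc D[\hbar^{\pm1}]$ and $\gr\mc M$ into $\mc M_0[\hbar^{\pm1}]$. Hence $j(\mc M_0)\geq b+r$, which means that $\mc M_0$ is holonomic.
\end{proof}

\subsection{Proof of Theorem \ref{Th:main}}
Let $\wh\bM$ be the $(t,\hbar)$-adic completion of $\bigl(\bigoplus_p\hbar^pG_p\bM\bigr)[t]$, so that $\wh\bM/\hbar\wh\bM=(\gr\bM)[[t]]$. Define
\[
U=\exp\Bigl(\sum_jt_j\hbar^{\Delta_j-1}\alpha_j\Bigr),\qquad
\Psi\colon\wh\bM\to\mc N[[t,\hbar]],\quad m\mapsto[Um],
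\]
and let $\mc M$ be the image of $\Psi$. The ring $\wh{\mc R}$ acts on $\mc N[[t,\hbar]]$, with $\xi_j$ acting by $\hbar\,\partial/\partial t_j$ and $\eta_i$ by $\hbar^3\nabla_{\partial_i}$.

For $a\in V_\Delta$ we have, at the point $Q_j$,
\[
[\hbar^{\Delta_j-1}\alpha_j,\hbar^\Delta a(z)]=\sum_{k\geq0}(-1)^kz^{-1-k}\,\hbar^{\Delta_j+\Delta-1}\bigl((a_j)_{(k)}a\bigr)(z),
\]
and $(a_j)_{(k)}a$ has weight $\Delta_j+\Delta-1-k$. Hence, at any marked point $P$, the field $U^{-1}\hbar^\Delta a(z)U$ acts on $\wh\bM$ and reduces to $\sigma_P(a)$ modulo $\hbar$. This has two consequences.

First, $\mc M$ is an $\wh{\mc R}$-submodule. Indeed, $\xi_j$ lifts to the operator $\hbar\,\partial/\partial t_j+\hbar^{\Delta_j}\alpha_j$ on $\wh\bM$, which reduces to the symbol $\xi_j$ modulo $\hbar$. By (C2), and since $\omega$ has weight $2$, the operator $\eta_i$ lifts to an operator with image in $\hbar\wh\bM$. So power series in $t,\eta,\hbar$ lift as well, and $\eta_i\mc M\subset\hbar\mc M$.

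Second, the operator $U^{-1}\hbar^\Delta a[f]U$ maps $\wh\bM$ into $\ker\Psi$, and by (C1) it reduces to $\ell(a,f)$ modulo $\hbar$. As $\Psi$ is continuous, $\mc M/\hbar\mc M$ is a quotient of $\mc A\otimes W$ as an $\mc O(B)[\xi][[t]]$-module.

The module $\mc M\subset\mc N[[t,\hbar]]$ is $\hbar$-adically separated and has no $\hbar$-torsion. By Proposition \ref{Pro:dim}, it is therefore generated over $\wh{\mc R}$ by $\Psi(W)$, and Lemma \ref{Lem:deg} applies to the kernel $I$ of $\wh{\mc R}\otimes W\to\mc M$. So $\mc M_0$ is holonomic. Inverse images preserve holonomicity \cite[Chapter 3]{HTT}, and hence
\[
\mc N_0=\mc M_0\big/\textstyle\sum_j\tau_j\mc M_0
\]
is a holonomic $D_B$-module.

We compare $\mc N_0$ with $\mc N$. For a multi-index $\kappa$, put $|\kappa|=\sum\kappa_j\Delta_j$. Define a $D_B$-linear map
\[
\phi_\kappa\colon D(B)\otimes W\to\mc N,\qquad D\otimes w\mapsto D[\alpha^\kappa w],
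\]
and let $\mc N_{\leq p}$ be the sum of the images of the $\phi_\kappa$ with $|\kappa|\leq p$. Let $Y=\sum_k\hbar^kY_k\in\wh{\mc R}\otimes W$. Write $Y_k\equiv\sum_\kappa\xi^\kappa Y_{k,\kappa}$ modulo $\sum_j\tau_j\mc D\otimes W$, with $Y_{k,\kappa}\in D(B)\otimes W$. The image of $Y$ in $\mc M$, evaluated at $t=0$, is
\begin{equation}\label{eq:eval}
\sum_{k,\kappa}\hbar^{k+|\kappa|}\phi_\kappa(Y_{k,\kappa}).
\end{equation}
For $m\in G_p\bM$, the element $\hbar^p[m]=\Psi(\hbar^pm)|_{t=0}$ is of this form. So $[m]\in\mc N_{\leq p}$, and the filtration is exhaustive.

If $Y\in I$, then \eqref{eq:eval} vanishes. Let $Y_{k_0}$ be the lowest nonzero coefficient of $Y$. The coefficient of $\hbar^{k_0+p}$ in \eqref{eq:eval} gives
\[
\sum_{|\kappa|=p}\phi_\kappa(Y_{k_0,\kappa})\in\mc N_{\leq p-1}\qquad\text{for all }p.
\]
Therefore the $\phi_\kappa$ induce a surjection of $D_B$-modules
\[
\mc N_0\twoheadrightarrow\bigoplus_{p\geq0}\mc N_{\leq p}/\mc N_{\leq p-1}.
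\]
So only finitely many summands are nonzero, and each is holonomic. Hence $\mc N$ is holonomic. \qed

\section{Examples}\label{sec:ex}

Let $V$ be a quasi-lisse simple affine vertex algebra at a non-critical level, for instance an admissible one or one from the Deligne series of \cite{AK}. Then $X$ lies in the nilpotent cone. Every highest weight $V$-module is holonomic. Indeed, take for $W$ the highest weight line. It is killed by the positive modes of the currents and is stable under a Borel subalgebra $\mf b$, so $Z\subset X\cap\mf b^\perp$. This set is isotropic in each nilpotent orbit \cite[Theorem 3.3.7]{CG}. Thus Theorem \ref{Th:main} applies to all highest weight modules, ordinary or not.

For lisse $V$ and ordinary modules, $\mc N$ is coherent over $\mc O_B$ and hence is a vector bundle \cite{DGT2}. This does not extend to the quasi-lisse case.

\begin{Pro}
Let $V$ be the simple affine vertex algebra of $\mf{sl}_2$ at the admissible level $-1/2$, and let $M_1=M_2=V$. There is a family of smooth curves of genus three for which $\mc N$ is not coherent over $\mc O_B$.
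\end{Pro}

\begin{proof}
The algebra $V$ is the even part of the $\beta\gamma$-system with both generators of weight $1/2$. Take a family over a smooth affine curve $B$ with exactly one hyperelliptic fiber, over $0\in B$. After an \'etale base change, the $g^1_2$ of this fiber extends to a family $\delta$ of even theta characteristics, and $h^0(\delta)=0$ on the other fibers.

Over $B\setminus0$, let $\mathsf S$ be the unique section of $\delta(P_2)$ with leading coefficient $1$ at $P_2$. It has a pole along the fiber over $0$. Otherwise its restriction to that fiber, multiplied by a section of the $g^1_2$ not vanishing at $P_2$, would be a differential with a single simple pole. So, for general $P_1$, the function $\mathsf S(P_1)$ has a pole at $0$.

Wick's formula with the Szeg\H{o} kernel of $\delta$ defines a conformal block of the $\beta\gamma$-system over $B\setminus0$. Its restriction to $V\otimes V$ is an $\mc O(B)$-linear map $\mc N\to\mc O(B\setminus0)$ with
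\[
\beta_{(-1)}^{2k}\vac\otimes\gamma_{(-1)}^{2k}\vac\mapsto(2k)!\,\mathsf S(P_1)^{2k}.
\]
The image contains poles of unbounded order, so it is not finitely generated.
\end{proof}

\begin{Rem}
For the Weierstrass family with $n=1$ and $M_1=V$, the module $\mc N$ is that of \cite[Proposition 5.2]{AK} with the discriminant inverted (see \cite{SYZ}). There Theorem \ref{Th:main} gives an MLDE with meromorphic modular coefficients. That the coefficients can be taken holomorphic is an additional conclusion of the genus one argument of \cite{AK}. We do not know whether $\mc N$ always has regular singularities, and we make no claim about the convergence of sewing series in higher genus.
\end{Rem}

\end{document}
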